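# Affine Springer fibers and depth zero $L$-packets in arbitrary characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive group over $F=\mathbb F_q((t))$ that splits over an unramified extension. Bezrukavnikov and Varshavsky expressed the endoscopic characters of depth zero $L$-packets in general position through the homology of affine Springer fibers, provided that the characteristic $p$ exceeds twice the Coxeter number. We prove this formula, and its consequences for stability and endoscopy, for every $p$ and without the general position hypothesis. The main step is a local proof, in every characteristic, of a conjecture of Goresky–Kottwitz–MacPherson and Bezrukavnikov–Varshavsky: the center of the group algebra of the extended affine Weyl group acts on the homology of an affine Springer fiber through the component group of the centralizer.

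## Introduction

**0.1. Aim of the paper.** Let $F=\mathbb F_q((t))$, with characteristic $p$ and absolute Galois group $\Gamma$. Let $G$ be a connected reductive group over $F$, let $T\subseteq G$ be an unramified elliptic maximal torus, and let $\theta$ be a depth zero character of $T(F)$.

Each embedding $j:T\hookrightarrow G$ in the stable class of the inclusion yields a Deligne–Lusztig virtual representation of a maximal parahoric subgroup. Call $\theta$ *non-singular* if it is so, in the sense of [DL, 5.15], in each of the resulting finite reductive groups. In that case compact induction produces virtual supercuspidal representations $\pi_j$. For $\kappa\in\widehat T^{\Gamma}$ put
$$\Theta^\kappa=\sum_j\langle\kappa,\operatorname{inv}(j)\rangle\,\chi_{\pi_j},$$
where $j$ runs over $G(F)$-conjugacy classes. For $\theta$ in general position the $\pm\pi_j$ form the $L$-packet of [KV, DR]. For non-singular $\theta$ they may be reducible, as in [Ka2].

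Bezrukavnikov and Varshavsky [BV] described $\Theta^\kappa$ geometrically and deduced its endoscopic properties. They assumed that $\theta$ is in general position and that $p>2h$, where $h$ is the Coxeter number. We remove both assumptions.

**0.2. Main results.** Let $\Lambda=X_*(T)$ and let $\overline T$ be the reduction of $T$. The affine Springer fiber $\mathrm{Fl}_\gamma$ is a finite disjoint union of pieces $\mathrm{Fl}_\gamma^s$ indexed by $s\in\overline T$. Its homology carries an action of $\Lambda$ and a twisted Frobenius operator $u$ (see 1.2 and 3.1).

**Theorem A.** *Let $p$ be arbitrary and $\theta$ non-singular. For every compact regular semisimple $\gamma\in G(F)$,*
$$\Theta^\kappa(\gamma)=\sum_{s\in\overline T(\mathbb F_q)}\theta(s)\sum_{a,b}(-1)^{a+b}\operatorname{Tr}\big(u,\,H_b(\Lambda,H_a(\mathrm{Fl}^s_\gamma)\otimes\kappa)\big).$$

The local system attached to $\theta$ in [BV] is constant on each $\mathrm{Fl}^s_\gamma$, so this is the formula of [BV, Theorem 4.4.8].

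**Theorem B.** *Under the same hypotheses, $\Theta^\kappa$ is $\mathcal E_{T,\kappa}$-stable on the regular semisimple locus, where $\mathcal E_{T,\kappa}$ is the endoscopic datum of $(T,\kappa)$. The function $\Theta^1$ is stable and is compatible with all inner twistings.*

Theorem 3.3.3 also compares the functions $\Theta^\kappa$ on different inner forms for $\kappa\neq1$. Both theorems hold for singular $\theta$ too, once characters are replaced by the truncated orbital integrals of 3.2.

Theorems A and B rest on the following result.

**Theorem C.** *Let $k$ be any algebraically closed field and $G$ a connected reductive group over $k$, with cocharacter lattice $\Lambda$ and Weyl group $W$. Let $\gamma$ be a regular semisimple element of $G(k((t)))$ or of its Lie algebra, with connected centralizer $T_\gamma$. Then for every $\mu\in\Lambda$ the element $\sum_{\lambda\in W\mu}\lambda$ acts on $H_i(\mathrm{Fl}_\gamma)$ as*
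$$\sum_{\lambda}[\lambda]^{-1}\in\overline{\mathbb Q}_\ell[\pi_0(LT_\gamma)],$$
*where $\lambda$ runs over the cocharacters of $T_\gamma$ conjugate to $\mu$.*

This is the homological part of the conjecture of Goresky–Kottwitz–MacPherson and Bezrukavnikov–Varshavsky recorded in the introduction of [Yun2], with the sign convention of [BV, B.3.5]. In characteristic $0$ or $p>2h$, Yun proved the conjecture for compactly supported cohomology, and for homology after passing to the graded pieces of a filtration.

**0.3. Outline of proofs.**

(a) We realize the affine Springer action by top-dimensional cycles on a Steinberg variety. This makes it act on finite type truncations of $\mathrm{Fl}_\gamma$.

(b) We then perform a Hecke modification of type $\mu$ at a point $t=x$ near $t=0$. There $\gamma$ has regular semisimple reduction, so the modifications preserved by $\gamma$ are given by cocharacters of $T_\gamma$. Letting $x$ tend to $0$ produces a Steinberg cycle that does not depend on $\gamma$. We identify it by testing on a single $\gamma$. This proves Theorem C, already on truncations.

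(c) It follows that the homology groups of the truncations form a finitely generated module over a Rees algebra of $\Lambda$. The Lefschetz formula then gives Theorem A. Theorem B follows from Theorems A and C.

**0.4. Comparison with earlier work.**

(a) The bound $p>2h$ in [BV], which is also assumed in [BKV], is inherited from Yun's theorem, whose proof uses the Hitchin fibration. We use neither that theorem nor the injectivity theorem of [BV2].

(b) Separating the point of modification from the point carrying the Iwahori structure is Gaitsgory's idea [Ga], and Yun uses it globally in [Yun2]. Constructions of Weyl group actions by Steinberg cycles appear in [KL1] and [Yun1]. From [BV] we take Rees modules, the generalized trace, and the passage from the character formula to endoscopy. The parametrization of inner forms follows [DR] and [Ka1].

(c) Over $p$-adic fields, with restrictions on $p$, stability in general position was proved in [KV, DR] and the endoscopic property in [KV]. More recently, Fu [Fu] and Kazhdan–Varshavsky [KV2] obtained stability and an endoscopic decomposition for elliptic Fargues–Scholze packets. They use a formula of [HKW] for Hecke operators at elliptic elements, of which Theorem C is a homological relative. Our results concern explicit representations at all regular semisimple elements.

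(d) We do not treat mixed characteristic, ramified groups, or the perversity results of [BKV].

**0.5. Notation and conventions.** Throughout, $k$ is algebraically closed, $K=k((t))$, $\mathcal O=k[[t]]$, and $\ell\neq\operatorname{char}k$. Cohomology has coefficients in $\overline{\mathbb Q}_\ell$, so we ignore nilpotents. For projective $Y$ we set $H_i(Y)=H^i(Y)^*$, and for ind-projective schemes we take colimits. A trace on $H_*$ is an alternating sum.

**0.6. Plan of the paper.** Section 1 constructs the action. Section 2 proves Theorem C and a finiteness statement. Section 3 formulates the precise versions of Theorems A and B, and Section 4 proves them. Appendix A contains a lemma on traces.

## 1. Steinberg correspondences and the affine Springer action

### 1.1. Transfers

**1.1.1. Definition.** A *transfer* for a proper representable morphism $\pi:Z\to Y$ is a morphism $\tau:R\pi_*\overline{\mathbb Q}_\ell\to\overline{\mathbb Q}_\ell$. It induces maps $\tau:H^i(Z)\to H^i(Y)$. For example, summation over the fibers of a finite étale morphism is a transfer.

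By proper base change, transfers pull back along any $Y'\to Y$, compatibly with pullback of cohomology classes. They can also be composed, and pushed forward along morphisms of proper $Y$-stacks. Both operations commute with pullback.

**Lemma 1.1.2.** *Let $Y$ be a smooth Artin stack of finite type over $k$ and of pure dimension $d$. Let $U\subseteq Y$ be open, and suppose that $Z'=Z\smallsetminus\pi^{-1}(U)$ has dimension less than $d$. Then every transfer over $U$ extends uniquely to a transfer over $Y$.*

*Proof.* The space of transfers is $H^0(Z,\pi^!\overline{\mathbb Q}_\ell)=H^{-2d}(Z,\omega_Z)(-d)$. The dualizing complex $\omega_{Z'}$ lives in degrees at least $2-2d$. Hence $H^i(Z',\omega_{Z'})=0$ for $i=-2d$ and $i=1-2d$, and the localization sequence gives the claim. ∎

### 1.2. Construction of the action

**1.2.1. Set up.** Let $G\supseteq B\supseteq T$ be a connected reductive group over $k$, a Borel subgroup and a maximal torus. Let $I\subseteq LG$ be the corresponding Iwahori subgroup. Put $\mathrm{Fl}=LG/I$, and let $\mathrm{Gr}$ be the affine Grassmannian, with orbits $\mathrm{Gr}^\mu$. Embed $\Lambda=X_*(T)$ in $\widetilde W=N_G(T)(K)/T(\mathcal O)$ by $\lambda\mapsto\lambda(t)$, and let $\Lambda^{\mathrm{sc}}\subseteq\Lambda$ be the coroot lattice.

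For $\gamma\in G(K)$ let $\mathrm{Fl}_\gamma$ be its fixed locus. Sending $gI$ to the image of $g^{-1}\gamma g\in I$ in $T$ defines a map $\mathrm{Fl}_\gamma\to T$. Its image is finite, because the eigenvalues of $\gamma$ in a faithful representation leave finitely many possibilities. For $Y\subseteq\mathrm{Fl}_\gamma$ we write $Y^s$ for the fiber over $s$, and $Y^{0,s}$ for its part in the neutral component of $\mathrm{Fl}$.

**1.2.2. Regular elements.** Call $s\in T$ regular if $\alpha(s)\ne1$ for all roots $\alpha$. The conjugation map $G\times T^{\mathrm{reg}}\to G$ is smooth. So an element of $G(\mathcal O)$ with regular semisimple reduction is $G(\mathcal O)$-conjugate into $T(\mathcal O)$. If it lies in $I$, it is $I$-conjugate into $T(\mathcal O)$.

Let $a\in T(\mathcal O)$ have regular reduction. By the Iwasawa decomposition, its fixed points on $\mathrm{Fl}$ and $\mathrm{Gr}$ are $\widetilde W$ and $\Lambda$. At such a point, the tangent space to the $I$-orbit or $G(\mathcal O)$-orbit is built from root spaces, so $a$ has no eigenvalue $1$ on it.

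**1.2.3. A length function.** Fix a closed embedding $G_K\hookrightarrow GL(V_1)$, put $V=V_1\oplus V_1^*$, and fix an $I$-stable lattice $\mathcal V\subseteq V$. Define
$$\|g\|=\min\{m: g\mathcal V\subseteq t^{-m}\mathcal V\}.$$
This function is subadditive and $I$-biinvariant. Since $\det V$ is trivial, the locus $\mathrm{Fl}_{\le m}=\{gI:\|g\|\le m\}$ is a closed finite union of $I$-orbits.

For $\lambda\in\Lambda$ we have $\|\lambda\|=\max_\chi\langle\chi,\lambda\rangle$, where $\chi$ runs over the weights of $V$. This is a $W$-invariant norm, so it is defined on the cocharacters of any maximal torus.

**1.2.4. Construction.**

(a) Let $I_N$ be the image of $I$ in $G(k[t]/t^N)$, with $N$ so large that $I$ acts on $\mathrm{Fl}_{\le m}$ through $I_N$. Put
$$Z_m=\{(a,y)\in I_N\times\mathrm{Fl}_{\le m}:ay=y\},\qquad \mathcal Z_m=[Z_m/I_N]\longrightarrow\mathcal C_N=[I_N/I_N],$$
where $I_N$ acts on itself by conjugation. The group $I\cap wIw^{-1}$ is connected. Hence the part $Z(w)$ of $Z_m$ lying over $IwI/I$ is irreducible of dimension $\dim I_N$.

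(b) Let $U\subseteq I_N$ consist of the elements with regular image in $T$. By 1.2.2, each $Z(w)|_U\to U$ is étale and bijective, hence an isomorphism. So $Z_m|_U$ is a disjoint union of copies of $U$, and it is dense in $Z_m$.

By Lemma 1.1.2, transfers for $\mathcal Z_m\to\mathcal C_N$ therefore correspond bijectively to elements
$$c=\sum_{\|w\|\le m}c_w w\in\overline{\mathbb Q}_\ell[\widetilde W].$$
The transfer $\tau_c$ is characterized by its stalk at any one regular $s\in T$, which is $\varphi\mapsto\sum c_w\varphi(w)$. By uniqueness, $\tau_c$ is compatible with increasing $m$ and with passing to larger finite type quotients of $I$.

(c) Let $Y\subseteq\mathrm{Fl}_\gamma$ be closed of finite type. It maps to $\mathcal C_N$ by $gI\mapsto g^{-1}\gamma g$. The pullback of $\mathcal Z_m$ is
$$Y[m]=\{(gI,g'I)\in Y\times\mathrm{Fl}_\gamma:\|g^{-1}g'\|\le m\}.$$
Suppose that the second projection of $Y[m]$ lies in a closed finite type subscheme $Y'\subseteq\mathrm{Fl}_\gamma$. Define $r(c):H_i(Y)\to H_i(Y')$ as the transpose of
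$$H^i(Y')\longrightarrow H^i(Y[m])\xrightarrow{\ \tau_c\ }H^i(Y),$$
and put $\rho(w)=r(w^{-1})$. These maps are compatible with enlarging $Y$ and $Y'$.

**Proposition 1.2.5.**

*(a) The map $r(1)$ is induced by the inclusion. We have $r(c')r(c)=r(cc')$ whenever the three maps are defined with bounds $m'$, $m$ and $m+m'$.*

*(b) The maps $r(c)$ commute with left translations by $G(K)$, and are compatible with isomorphisms of triples $(G_K,T,I)$, including semilinear ones. The map $\rho(w)$ sends $H_i(Y^s)$ to $H_i(Y'^{\,w(s)})$.*

*(c) Let $P\supseteq I$ be a parahoric subgroup with Weyl group $W_P$, and let $Y$ be the preimage in $\mathrm{Fl}_\gamma$ of a closed finite type subscheme of $LG/P$. For $w\in W_P$, the map $\rho(w)$ is the Springer automorphism of $H_i(Y)$ followed by $H_i(Y)\to H_i(Y')$.*

*In particular, $\rho$ is Lusztig's action [Lu2] of $\widetilde W$ on $H_i(\mathrm{Fl}_\gamma)$, normalized as in [BV, 2.2].*

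*Proof.* (a) The transfer $\tau_1$ is restriction to the section $Z(1)$. For $N\gg N'$, the rule $(a,gI)\mapsto g^{-1}ag$ defines a map $\mathcal Z_m\to\mathcal C_{N'}$. Pull $\tau_{c'}$ back along it, compose with $\tau_c$, and push forward to $\mathcal Z_{m+m'}$ by forgetting the intermediate flag. The resulting transfer has stalk $\varphi\mapsto\sum c_wc'_{w'}\varphi(ww')$ at a regular $s$, so it is $\tau_{cc'}$. Now pull back to $Y$.

(b) The first assertion follows from the construction and the characterization of $\tau_c$. By Lemma 1.1.2, $\tau_w$ is pushed forward from the closure of $Z(w)$. For $(a,gI)$ in $Z(w)$, and hence in its closure, the image of $g^{-1}ag$ in $T$ is $w^{-1}$ applied to the image of $a$. This gives the second assertion.

(c) Let $M$ be the reductive quotient of $P$, let $\overline B\subseteq M$ be the image of $I$, and consider $\pi:[\overline B/\overline B]\to[M/M]$. By adjunction and base change, an endomorphism of $R\pi_*\overline{\mathbb Q}_\ell$ is the same as a transfer $\tau$ for the first projection of the fiber square of $\pi$. After any base change it acts on cohomology as $\tau\circ\mathrm{pr}_2^*$.

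The pullback of this projection to $\mathcal C_N$ is the part of $\mathcal Z_m$ over $P/I$. The Springer automorphisms are deck transformations over the regular semisimple locus. Comparing stalks at a regular $s$ proves (c).

Finally, if $\omega\in\widetilde W$ normalizes $I$, then $\rho(\omega)$ is induced by $gI\mapsto g\omega^{-1}I$. Such elements and the groups $W_P$ generate $\widetilde W$. ∎

## 2. Compatibility of actions and finiteness

### 2.1. Formulation

**2.1.1. The centralizer.** Let $\gamma\in G(K)$ be regular semisimple, with connected centralizer $T_\gamma$, and put $\Lambda_\gamma=X_*(T_\gamma)$. Conjugation identifies $\Lambda_\gamma$ with $\Lambda$ up to $W$. We write $\lambda\sim\mu$ if $\lambda\in\Lambda_\gamma$ corresponds to an element of $W\mu$.

Choose a finite Galois extension $K'=k((t'))$ of $K$ that splits $T_\gamma$, with group $\Delta$. It may be wildly ramified. Put
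$$\varpi_\lambda=\operatorname{Nm}_{K'/K}\lambda(t')\in T_\gamma(K)\qquad(\lambda\in\Lambda_\gamma).$$
The group $T_\gamma(K)$ acts on $H_i(\mathrm{Fl}_\gamma)$ through $\pi_0(LT_\gamma)=(\Lambda_\gamma)_\Delta$, and $\varpi_\lambda$ represents the class $[\lambda]$ (see [Ko, §7]).

**2.1.2. Truncations.** Let $E\subseteq\operatorname{End}_K(V)$ be the étale algebra of endomorphisms that are scalar on each weight space of $T_\gamma$ in $V\otimes K'$. Fix a lattice $\mathcal V_\gamma\subseteq V$ stable under the maximal order $\mathcal O_E$, and set
$$Y_n=\{gI\in\mathrm{Fl}_\gamma: g\mathcal V\subseteq t^{-n}\mathcal V_\gamma\}.$$
These projective schemes exhaust $\mathrm{Fl}_\gamma$. They have the following properties.

(a) If $c$ is supported on $\{\|w\|\le m\}$, then $r(c):H_i(Y_n)\to H_i(Y_{n+m})$ is defined.

(b) We have $\varpi_\lambda Y_n\subseteq Y_{n+\|\lambda\|}$. Indeed, the valuation of $\chi(\varpi_\lambda)$ is the average of $\langle\chi,\delta\lambda\rangle$ over $\delta\in\Delta$, so $t^{\|\lambda\|}\varpi_\lambda\in\mathcal O_E$.

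(c) For the same reason, the connected pro-algebraic group $k[[t']]^\times$ preserves $Y_n$ when it acts through $a\mapsto\operatorname{Nm}\lambda(a)$.

**Theorem 2.1.3.** *For $\mu\in\Lambda$, $m\ge\|\mu\|$ and all $n,i$, we have*
$$r\Big(\sum_{\lambda\in W\mu}\lambda\Big)=\sum_{\lambda\sim\mu}(\varpi_\lambda)_*\ :\ H_i(Y_n)\longrightarrow H_i(Y_{n+m}).$$

Passing to the colimit in $n$ gives Theorem C for groups.

### 2.2. Proof of Theorem 2.1.3

The first three steps do not involve $\gamma$.

**Step 1.** For a $k[x]$-algebra $R$, let $D_R$ be the completion of $R[t]$ along $t(t-x)$, and put $D_R^\circ=D_R[1/t(t-x)]$. Let $\mathcal Gr\to\mathbb A^1=\operatorname{Spec}k[x]$ classify $G$-torsors on $D_R$ with a trivialization on $D_R^\circ$ and a $B$-reduction along $t=0$. It is a $G/B$-bundle over a Beilinson–Drinfeld Grassmannian, so it is ind-projective (compare [Ga]).

Equivalently, $\mathcal Gr$ is the quotient of $R\mapsto G(D_R^\circ)$ by
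$$\mathcal I(R)=\{g\in G(D_R):g|_{t=0}\in B(R)\}.$$
Its fiber at $x=0$ is $\mathrm{Fl}$. Its other fibers are $\mathrm{Fl}\times\mathrm{Gr}$, where the second factor is formed with the coordinate $z=t-x$.

**Step 2.** Let $X\subseteq\mathcal Gr$ be the closure of $X^\circ=\{1\}\times\mathrm{Gr}^\mu\times\mathbb G_m$. It is flat and projective over $\mathbb A^1$, and $\mathcal I$-stable. For large $N$, the group $\mathcal I$ acts on $X$ through its reduction $H$ modulo $(t(t-x))^N$. This is a smooth group scheme over $\mathbb A^1$ with connected fibers, and its fiber at $0$ is $I_{2N}$. Thus $\mathcal C=[H/H]$ is smooth and irreducible, with fiber $\mathcal C_{2N}$ at $0$.

Let $U'\subseteq H$ be the open set where $x\neq0$ and the value at $t=x$ is regular semisimple. Consider
$$Z^\circ=\{(a,y)\in U'\times_{\mathbb A^1}X^\circ:ay=y\}.$$
By 1.2.2, the separated map $Z^\circ\to U'$ is étale, and all its geometric fibers have $|W\mu|$ points. Hence it is finite.

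Let $Z$ be the closure of $Z^\circ$ in $H\times_{\mathbb A^1}X$. It is $H$-stable and satisfies $Z|_{U'}=Z^\circ$ and $\dim(Z\smallsetminus Z^\circ)<\dim H$. By Lemma 1.1.2, summation over the fibers extends to a transfer $\tau$ for $[Z/H]\to\mathcal C$.

**Step 3.** We claim that the fiber $X_0$ lies in $\mathrm{Fl}_{\le m}$. Base change to $k[[x]]$. Then each $D_R$ is a $t$-torsion-free algebra over $k[[x,t]]\supseteq\mathcal O$, and $\mathcal I(R)$ is the group of $D_R$-points of the smooth Iwahori model of $G$ over $\mathcal O$. That model acts on $\mathcal V$ by [BT, 1.7]. Therefore
$$g(\mathcal V\otimes_{\mathcal O}D_R)\subseteq(t-x)^{-m}(\mathcal V\otimes_{\mathcal O}D_R)$$
is a well-defined closed condition on $\mathcal Gr$. It holds on the generic fiber of $X$ because $m\ge\|\mu\|$, and hence on $X_0$ by flatness.

Thus $Z_0$ is a closed subscheme of $Z_m$. By 1.2.4(b), the restriction of $\tau$ to $x=0$, pushed forward to $\mathcal Z_m$, equals $\tau_c$ for some $c\in\overline{\mathbb Q}_\ell[\widetilde W]$. This element $c$ is independent of $\gamma$.

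**Step 4.** Write $t=f(t')$. Let $S=\operatorname{Spec}k[[x']]$, mapped to $\mathbb A^1$ by $x=f(x')$, and let $k'$ be an algebraic closure of $k((x'))$. Over $S$ we have $D=k[[x',t]]$. So $\gamma\in G(D[1/t])$ acts on $\mathcal Gr_S$.

By Beauville–Laszlo gluing, the torsors whose trivialization extends to $D_R[1/t]$ give a $\gamma$-equivariant map $\iota:\mathrm{Fl}\times S\to\mathcal Gr_S$. It is the identity on the special fiber, and $y\mapsto(y,1)$ over $k'$.

Put $Y=Y_n$. A $\gamma$-fixed point $g\mathcal I$ determines the point $g^{-1}\gamma g$ of $\mathcal C$, so $\iota$ gives a map $Y\times S\to\mathcal C$. Let $\widetilde Y\to Y\times S$ be the pullback of $[Z/H]$, with its transfer $\tau$. Sending a point $y\in X$ over $g\mathcal I$ to $gy$ defines an $S$-morphism
$$q:\widetilde Y\to\mathcal Gr_S.$$
On special fibers, $\widetilde Y_0\subseteq Y[m]$ and $q$ is the second projection.

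Over $k'$, the element $\gamma$ acts on the factor $\mathrm{Gr}$ through the Taylor expansion $K\to k'[[z]]$ at $t=x$. Modulo $z$ this is a field embedding, so the reduction of $\gamma$ is regular semisimple. As $K'/K$ is separable, the expansion extends uniquely to a map $K'\to k'[[z]]$ lifting the isomorphism $K'\to k((x'))$ given by $t'\mapsto x'$. This extension splits $T_\gamma$ over $k'[[z]]$. By 1.2.2,
$$\widetilde Y_{k'}=\bigsqcup_{\lambda\sim\mu}Y_{k'}.$$
On the copy indexed by $\lambda$, the map $q$ is $i_\lambda:y\mapsto(y,\lambda(z))$. The transfer $\tau$ is the sum over the copies.

**Step 5.** We now deform $\varpi_\lambda$ over $S$. Both $t-x$ and $\prod_{\delta\in\Delta}(\delta(t')-x')$ generate the kernel of the map $k[[x',t]]\to k[[t']]$ given by $x'\mapsto t'$. So they differ by a unit. Hence each $\delta(t')-x'$ is invertible in $D^\circ\otimes_KK'$, and we can define
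$$\varepsilon_\lambda=\operatorname{Nm}_{K'/K}\lambda(t'-x')\in T_\gamma(D^\circ),\qquad e_\lambda=\varepsilon_\lambda\cdot\iota:Y\times S\to\mathcal Gr_S.$$
On the special fiber, $e_\lambda$ is translation by $\varpi_\lambda$.

In $k'[[z]]$ the elements $\delta(t')-x'$ with $\delta\neq1$ are units, so $t'-x'$ is a uniformizer. Thus the component of $\varepsilon_\lambda$ at $t=x$ lies in $\lambda(z)T_\gamma(k'[[z]])$. Its component at $t=0$ is $b_\lambda=\operatorname{Nm}\lambda(t'-x')$, where now $t'-x'\in k'[[t']]^\times$. Over $k'$ we therefore have
$$e_\lambda=i_\lambda\circ b_\lambda.$$
By 2.1.2(c), $b_\lambda$ comes from a connected group acting on $Y_{k'}$. So it acts trivially on $H^i(Y_{k'})$.

**Step 6.** Let $\mathcal Y\subseteq\mathcal Gr_S$ be the union of the images of $q$ and of the $e_\lambda$ for $\lambda\sim\mu$. It is projective over $S$, and its special fiber $\mathcal Y_0$ lies in $Y_{n+m}$.

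Let $\alpha\in H^i(Y_{n+m})$. By proper base change, $\alpha|_{\mathcal Y_0}$ extends to a class $\widetilde\alpha\in H^i(\mathcal Y)$. Consider
$$\tau(q^*\widetilde\alpha)-\sum_{\lambda\sim\mu}e_\lambda^*\widetilde\alpha\ \in\ H^i(Y\times S).$$
By Steps 4 and 5, this class vanishes on $Y_{k'}$. The restriction $H^i(Y\times S)\to H^i(Y_{k'})$ is an isomorphism, so the class is zero. Restricting to the special fiber and transposing gives
$$r(c)=\sum_{\lambda\sim\mu}(\varpi_\lambda)_*:H_i(Y_n)\to H_i(Y_{n+m}).\tag{2.1}$$

**Step 7.** It remains to compute $c$. Apply (2.1) to a regular element $\gamma\in T(k)$, with $K'=K$. Then $H_0(\mathrm{Fl}_\gamma)=\overline{\mathbb Q}_\ell[\widetilde W]$, the operator $r(c)$ is right multiplication by $c$, and $\varpi_\lambda$ is left multiplication by $\lambda$. Evaluating at $1$ gives $c=\sum_{\lambda\in W\mu}\lambda$. ∎

**2.2.1. The Lie algebra case.** Let $\gamma\in\mathfrak g(K)$ be regular semisimple, that is, geometrically conjugate to an element of $\mathfrak t$ on which no $d\alpha$ vanishes. In particular $\mathfrak t^{\mathrm{reg}}(k)\neq\emptyset$.

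Replace $[I_N/I_N]$ and $[H/H]$ by $[\operatorname{Lie}I_N/I_N]$ and $[\operatorname{Lie}H/H]$. Read "$a$ fixes $gI$" as $\operatorname{Ad}(g^{-1})a\in\operatorname{Lie}I$, and likewise for $\mathcal I$. Then $Z(w)$ is a vector bundle over $IwI/I$, again of dimension $\dim I_N$. The statements of 1.2.2 hold with $d\alpha(s)\ne0$ in place of $\alpha(s)\neq1$, and with eigenvalue $0$ in place of $1$.

These are the only properties of the fixed point schemes used above. So the construction and Steps 1–7 apply unchanged. The proof of 1.2.5(c) identifies $\rho$ with Lusztig's action whenever the latter is defined. This completes the proof of Theorem C.

### 2.3. Finiteness of homology

For a sublattice $L$ of $\Lambda$ or $\Lambda_\gamma$, let $A(L)$ be the algebra of the monoid $\{(\lambda,m)\in L\times\mathbb Z:\|\lambda\|\le m\}$, graded by $m$. It is finitely generated by Gordan's lemma. The graded space
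$$R_i=\bigoplus_nH_i(Y_n)$$
is an $A(\Lambda)$-module through $\rho$, and an $A(\Lambda_\gamma)$-module through the $\varpi_\lambda$.

The next lemma is due to Kazhdan and Lusztig [KL2] for Lie algebras. We include a proof valid in every characteristic.

**Lemma 2.3.1.** *Let $L=\Lambda_\gamma^\Delta$. For some $n$ we have $\mathrm{Fl}_\gamma=\bigcup_{\lambda\in L}\varpi_\lambda Y_n$.*

*Proof.* Choose a Borel subgroup $T_\gamma U_\gamma$ over $K'$. For $gI\in\mathrm{Fl}_\gamma$, the Iwasawa decomposition gives $g=avb$ with $a\in T_\gamma(K')$, $v\in U_\gamma(K')$ and $b$ in a fixed bounded subgroup. Then $v^{-1}\gamma v$ is bounded, uniformly in $g$.

Since $\gamma$ is regular, $v\mapsto\gamma^{-1}v^{-1}\gamma v$ is an automorphism of the variety $U_\gamma$. So $v$ is bounded. As $g$ is $\Delta$-invariant, each $a^{-1}\delta(a)$ is bounded too. Hence the valuation of $a$ lies within bounded distance of some $\lambda\in L$, and $\varpi_\lambda^{-1}g$ is bounded. ∎

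**Proposition 2.3.2.** *Each $R_i$ is finitely generated over $A(\Lambda)$, and $R_i=0$ for large $i$. Each $\bigoplus_nH_i(Y_n^{0,s})$ is finitely generated over $A(\Lambda^{\mathrm{sc}})$. In particular, $H_*(\mathrm{Fl}_\gamma)$ is finitely generated over $\overline{\mathbb Q}_\ell[\Lambda]$.*

*Proof.* The vanishing follows from Lemma 2.3.1, which bounds the dimension of $\mathrm{Fl}_\gamma$.

**Step 1.** Let $L=\Lambda_\gamma^\Delta$. Decompose $V$ into weight spaces $V_\beta$ for the maximal split subtorus of $T_\gamma$, with projectors $e_\beta\in\mathcal O_E$. Put
$$d_\beta(gI)=\min\{n:e_\beta g\mathcal V\subseteq t^{-n}\mathcal V_\gamma\}.$$
The sets $\{d_\beta\le n\}$ are closed in $\mathrm{Fl}_\gamma$, and $Y_n$ is their intersection over $\beta$. For $\lambda\in L$ we have $d_\beta(\varpi_\lambda y)=d_\beta(y)-\langle\beta,\lambda\rangle$.

For a tuple $\mathbf n=(n_\beta)$, let $X_{\mathbf n}\subseteq\mathrm{Fl}_\gamma$ be the locus where $d_\beta=n_\beta$ for all $\beta$. It is of finite type. The group $L$ permutes the nonempty $X_{\mathbf n}$ freely, with finitely many orbits by Lemma 2.3.1.

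The set of weights $\beta$ is stable under negation, so $d=\sum_\beta d_\beta$ is $L$-invariant. The loci $\{d\le e\}$ therefore form a finite $L$-stable filtration by closed subsets. On $\{d=e\}$ each $d_\beta$ is locally constant, because these functions are semicontinuous and have constant sum.

**Step 2.** We show that $R_i$ is finitely generated over the Noetherian ring $A(L)$. By the long exact sequences of the filtration, it suffices to treat the modules $\bigoplus_nH^i_c(Y_n\cap\{d=e\})^*$. Each is a finite direct sum, over $L$-orbits of tuples, of modules
$$H^i_c(X_{\mathbf n})^*\otimes\operatorname{Span}\{(\lambda,n)\in L\times\mathbb Z:\ n_\beta-\langle\beta,\lambda\rangle\le n\text{ for all }\beta\}.$$
After shifting the degree by $\max|n_\beta|$, the second factor is an ideal of $A(L)$. So it is finitely generated.

**Step 3.** It follows that $R_i$ is finitely generated over $A(\Lambda_\gamma)$. This algebra is finite over its $W$-invariants, so $R_i$ is finitely generated over them as well. By Theorem 2.1.3, the invariants act through operators coming from $A(\Lambda)$. This proves the first assertion.

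The summand $\bigoplus_nH_i(Y_n^s)$ is an $A(\Lambda)$-submodule. It is graded by $\pi_0(\mathrm{Fl})=\Lambda/\Lambda^{\mathrm{sc}}$, compatibly with the action. Every $A(\Lambda^{\mathrm{sc}})$-submodule of its neutral part is thus the neutral part of the $A(\Lambda)$-submodule it generates. Hence the neutral part is Noetherian. ∎

## 3. Geometric interpretation of characters and stability

From now on $F$, $G$, $T$ and $\theta$ are as in 0.1, with $\theta$ an arbitrary depth zero character. We take $k=\overline{\mathbb F}_q$ and denote Frobenius by $\sigma$. Since $T$ is elliptic, $\Lambda^\sigma$ is central and $\Lambda^{\mathrm{sc}}_\sigma$ is finite. We view $\kappa\in\widehat T^\Gamma$ as a $\sigma$-invariant character of $\Lambda$.

### 3.1. Rationality

**3.1.1. The operator $u$.** Choose an Iwahori subgroup $I\supseteq T(\mathcal O)$, so that Sections 1 and 2 apply to $(G_K,T,I)$. Choose $w\in\widetilde W$ with $\sigma(I)=wIw^{-1}$, and put $\Phi(gI)=\sigma(g)wI$. For $\gamma\in G(K)$ define
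$$u=\rho(w)\Phi_*:H_i(\mathrm{Fl}_\gamma)\to H_i(\mathrm{Fl}_{\sigma(\gamma)}).$$
Multiplying $w$ on the right by an element normalizing $I$ does not change $u$. So $u$ is independent of $w$, and it preserves the neutral component.

On homology, $\Phi_*$ is transport of structure by a semilinear automorphism. Proposition 1.2.5(b) therefore gives
$$u\rho(v)=\rho(\sigma(v))u,\qquad ug_*=\sigma(g)_*u\qquad(v\in\widetilde W,\ g\in G(K)),$$
and shows that $u$ sends the summand indexed by $s\in\overline T$ to that indexed by $\sigma(s)$. For $\gamma\in G(F)$, this is the operator $\widetilde u_I$ of [BV].

**3.1.2. Change of torus.** Let $g\in G^{\mathrm{sc}}(K)$ be such that $T'=gTg^{-1}$ is defined over $F$. Put $I'=gIg^{-1}$, and let $v'\in\widetilde W$ be the class of $g^{-1}\sigma(g)$. For $(T',I')$ we may take $w'=gv'wg^{-1}$. The isomorphism $yI'\mapsto ygI$ then carries $\Phi'$ to $\Phi$, and so carries $u'$ to $\rho(v')u$.

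Suppose that $g$ normalizes $T$, with class $v$. Then $\rho(v')u=\rho(v)^{-1}u\rho(v)$. Composing with $\rho(v)$ shows that the homology of $\mathrm{Fl}_\gamma$, with its $\Lambda$-action, its grading by $\overline T$, its neutral part and the operator $u$, is independent of $I$ up to isomorphism.

### 3.2. Deligne–Lusztig functions

**3.2.1. Embeddings.** The embeddings stably conjugate to the inclusion are the maps $j=\operatorname{Ad}(g)$ with $g\in G^{\mathrm{sc}}(K)$ and $g^{-1}\sigma(g)\in T^{\mathrm{sc}}(K)$. Since $H^1(F,G^{\mathrm{sc}})=1$, the class of $g^{-1}\sigma(g)$ identifies their $G^{\mathrm{sc}}(F)$-conjugacy classes with $H^1(F,T^{\mathrm{sc}})=\Lambda^{\mathrm{sc}}_\sigma$. We write $j_\lambda$ for a representative of the class $\lambda$.

Let $P_j$ be the unique $\sigma$-stable parahoric subgroup containing $j(T)(\mathcal O)$. Put $G_j=P_j(\mathbb F_q)$, and let $G_j^{\mathrm{sc}}$ be its preimage in $G^{\mathrm{sc}}(F)$. Let $f_j$ be the inflation to $G_j$ of the Deligne–Lusztig character $R^\theta_{j(\overline T)}$, extended by zero to $G(F)$.

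**3.2.2. Definition.** Let $\gamma\in G(F)$ be compact and regular semisimple. Take $V_1$ defined over $F$, take $\mathcal V$ and $\mathcal V_\gamma$ stable under $\sigma$, and take $\mathcal V$ stable under $P_j$. Put
$$\Theta^0_j(\gamma)=\lim_{n\to\infty}\ \sum_{\substack{g\in G^{\mathrm{sc}}(F)/G_j^{\mathrm{sc}}\\ g\mathcal V\subseteq t^{-n}\mathcal V_\gamma}}f_j(g^{-1}\gamma g).\tag{3.1}$$
We show in 4.1 that this sequence is eventually constant, and that its limit depends only on $\gamma$ and the $G^{\mathrm{sc}}(F)$-class of $j$.

Let $\Theta_j$ be the sum of the $\Theta^0_{j'}$ over the $G^{\mathrm{sc}}(F)$-classes $j'$ in the $G(F)$-class of $j$. Define
$$\Theta^\kappa=\sum_{j}\langle\kappa,\operatorname{inv}(j)\rangle\Theta_j=\sum_{\lambda\in\Lambda^{\mathrm{sc}}_\sigma}\kappa(\lambda)\Theta^0_{j_\lambda}.$$
Extend these functions by $\Theta(z\gamma)=\theta(z)\Theta(\gamma)$ for $z=\lambda(t)$ with $\lambda\in\Lambda^\sigma$, and by zero to the remaining regular semisimple elements.

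**Lemma 3.2.3** (compare [BV, 5.1.3])**.** *Put $J=Z(G)(F)G_j$. If $\theta$ is non-singular, then $\Theta_j$ is the character of $\pi_j=\operatorname{c-Ind}_J^{G(F)}R^\theta_{j(\overline T)}$, where $Z(G)(F)$ acts by $\theta$.*

*Proof.* By [DL, Theorem 8.3], $\pm R^\theta_{j(\overline T)}$ is cuspidal. So $\pm\pi_j$ is a finite sum of supercuspidal representations [MP, Proposition 6.6]. Since $J=G_j\times\Lambda^\sigma$, it suffices to consider compact $\gamma$.

We use the character formula for admissible compactly induced representations [BH, Appendix], as in [BV, 5.1.2]. For any compact open subgroup $Q$, sum $f_j(g^{-1}\gamma g)$ over each $Q$-orbit in $G(F)/J$. The formula says that almost all of these sums vanish and that their total is $\chi_{\pi_j}(\gamma)$.

We have $J=j(T)(F)G_j$, and Lang's theorem gives $G_j\subseteq G^{\mathrm{sc}}(F)j(T)(F)$. Hence the $G^{\mathrm{sc}}(F)$-orbits on $G(F)/J$ are indexed by the classes $j'$ of 3.2.2. The orbit of $j'$ is $G^{\mathrm{sc}}(F)/G^{\mathrm{sc}}_{j'}$, and on it the summand is $f_{j'}(g^{-1}\gamma g)$.

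Choose $Q\subseteq G_j$ stabilizing $\mathcal V_\gamma$. Then the finite sets in (3.1) are $Q$-stable and exhaust each orbit, which proves the lemma. ∎

For arbitrary $\theta$ and compact elliptic $\gamma$, the sum over $G(F)/J$ has finitely many nonzero terms. In that case $\Theta_j(\gamma)$ is the orbital integral of $f_j$.

### 3.3. Main results

**Theorem 3.3.1.** *For every $p$, every depth zero character $\theta$ and every compact regular semisimple $\gamma\in G(F)$, the limit (3.1) exists, and*
$$\Theta^\kappa(\gamma)=\sum_{s\in\overline T(\mathbb F_q)}\theta(s)\operatorname{Tr}\big(u,H_*(\Lambda,H_*(\mathrm{Fl}_\gamma^s)\otimes\kappa)\big).$$

The spaces on the right are finite-dimensional by Proposition 2.3.2. Together with Lemma 3.2.3, this gives Theorem A. Each $\Theta_j$ is recovered by Fourier inversion on $H^1(F,T)$.

**3.3.2. Notation.**

(a) For $\nu\in\Lambda$, the sum of the $\sigma$-orbit of $\nu$ is central. So $\operatorname{Ad}(\nu(t))\circ\sigma$ is the Frobenius of an inner form $G_\nu$ of $G$ containing $T$. Let $\Theta_\nu^\kappa$ be the function attached to $(G_\nu,T,\theta,\kappa)$.

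(b) Let $\gamma\in G(F)$ be regular semisimple and $\xi\in\widehat T_\gamma^{\,\Gamma}$. Identify $\Lambda_\gamma$ with $\Lambda$ by a conjugation. The two actions of $\Gamma$ then differ by elements $w_\delta\in W$, for $\delta\in\Gamma$. Let $W_\kappa$ be generated by the reflections $s_\alpha$ with $\kappa(\alpha^\vee)=1$.

The endoscopic data $\mathcal E_{T_\gamma,\xi}$ and $\mathcal E_{T,\kappa}$ are conjugate exactly when the identification can be chosen so that $\xi=\kappa$ and all $w_\delta$ lie in $W_\kappa$. Let $\Xi(\gamma,\kappa)$ be the finite set of such $\xi$. Each $\xi$ pairs with $T_\gamma(K)$ through $\pi_0(LT_\gamma)$.

**Theorem 3.3.3.** *Let $p$ and $\theta$ be arbitrary, and let $\gamma\in G(F)$ be regular semisimple.*

*(a) There are numbers $c_\xi$, for $\xi\in\Xi(\gamma,\kappa)$, with the following property. If $\nu\in\Lambda$ and $g\in G(K)$ satisfy $b:=g^{-1}\nu(t)\sigma(g)\in T_\gamma(K)$, so that $g\gamma g^{-1}\in G_\nu(F)$, then*
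$$\kappa(\nu)\,\Theta^\kappa_\nu(g\gamma g^{-1})=\sum_{\xi\in\Xi(\gamma,\kappa)}c_\xi\langle\xi,b\rangle.$$

*(b) Let $G'$ be any inner twist of $G$, with an embedding of $T$ stably conjugate to the given one. Then the functions $\Theta^1$ for $G$ and $G'$ agree on stably conjugate regular semisimple elements.*

For $\nu=0$, the elements $g\gamma g^{-1}$ are the stable conjugates $\gamma'$ of $\gamma$, and $b$ represents $\operatorname{inv}(\gamma,\gamma')$. In that case (a) is the definition of $\mathcal E_{T,\kappa}$-stability in [BV, 4.1.7]. So Theorem B follows.

## 4. Completion of proofs

### 4.1. Proof of Theorem 3.3.1

We use the following theorem of Lusztig [Lu1], whose restriction on $q$ was removed by Shoji [Sh, Theorem 5.5]. It identifies a Deligne–Lusztig character with the characteristic function of the complex induced from a torus (compare [BV, Theorem 1.3.4]).

**Theorem 4.1.1** (Lusztig, Shoji)**.** *Let $M$ be a connected reductive group over $\mathbb F_q$ and $\overline T$ a maximal torus over $\mathbb F_q$. Let $\overline B\supseteq\overline T$ be a Borel subgroup over $k$, with $\sigma(\overline B)=w\overline Bw^{-1}$. For $a\in M(\mathbb F_q)$, let $\mathcal B_a^s$ be the variety of cosets $g\overline B$ with $g^{-1}ag\in sR_u(\overline B)$. Let $u$ be Frobenius followed by the Springer action of $w$. Then for every character $\theta$ of $\overline T(\mathbb F_q)$,*
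$$R_{\overline T}^\theta(a)=\sum_{s\in\overline T(\mathbb F_q)}\theta(s)\operatorname{Tr}(u,H_*(\mathcal B^s_a)).$$

**Step 1.** First let $j$ be the inclusion, and let $P=P_j$ have reductive quotient $M$. By 3.1.2 we may take $I\subseteq P$ and $w\in W_P$.

Because $\mathcal V$ is $P$-stable, the neutral part of $Y_n$ is the full preimage in $\mathrm{Fl}_\gamma$ of a projective $\mathbb F_q$-subscheme $Y_{n,P}$ of the $\gamma$-fixed locus in $LG/P$. It is the pullback of $[\overline B/\overline B]\to[M/M]$ along $gP\mapsto g^{-1}\gamma g$. By Lang's theorem, $Y_{n,P}(\mathbb F_q)$ consists of the cosets in (3.1) with $g^{-1}\gamma g\in G_j$.

By Proposition 1.2.5(c), $u$ acts on $H_*(Y_n^{0,s})$ for $s\in\overline T(\mathbb F_q)$. Its transpose comes from a Weil structure on the direct image of the constant sheaf to $Y_{n,P}$, namely the natural one twisted by the Springer action of $w$. The Grothendieck–Lefschetz formula and Theorem 4.1.1 show that the $n$-th sum in (3.1) equals
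$$\sum_{s\in\overline T(\mathbb F_q)}\theta(s)\operatorname{Tr}(u,H_*(Y_n^{0,s})).$$

**Step 2.** By Proposition 2.3.2, $\bigoplus_nH_i(Y_n^{0,s})$ is finitely generated over $A(\Lambda^{\mathrm{sc}})$. Since $\|w^{\pm1}\|=0$, Proposition 1.2.5 shows that $u$ acts on this graded module $\sigma$-semilinearly. Also $\sigma$ has no nonzero fixed vector in $\Lambda^{\mathrm{sc}}$. By Proposition A.2, the sequence is eventually constant, and
$$\Theta_j^0(\gamma)=\sum_s\theta(s)\operatorname{Tr}_{\mathrm{gen}}\big(u,H_*(\mathrm{Fl}_\gamma^{0,s})\big).$$
The right side does not involve $V$ or the lattices.

**Step 3.** Apply this to the torus $j_\lambda(T)$. By 3.1.2, the effect is to replace $u$ by $\rho(\lambda)u$.

The lattice $\Lambda^{\mathrm{sc}}$ acts trivially on its own homology with any coefficients. So $\rho(\lambda)\otimes1$ acts on $H_*(\Lambda^{\mathrm{sc}},H_i(\mathrm{Fl}_\gamma^{0,s})\otimes\kappa')$ by $\kappa'(\lambda)^{-1}$. By definition (A.1),
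$$\Theta^0_{j_\lambda}(\gamma)=\frac1{|\Lambda^{\mathrm{sc}}_\sigma|}\sum_{\kappa'}\kappa'(\lambda)^{-1}\sum_s\theta(s)\operatorname{Tr}\big(u,H_*(\Lambda^{\mathrm{sc}},H_*(\mathrm{Fl}_\gamma^{0,s})\otimes\kappa')\big),$$
where $\kappa'$ runs over the characters of $\Lambda^{\mathrm{sc}}_\sigma$. Multiplying by $\kappa(\lambda)$ and summing over $\lambda$ gives
$$\Theta^\kappa(\gamma)=\sum_s\theta(s)\operatorname{Tr}\big(u,H_*(\Lambda^{\mathrm{sc}},H_*(\mathrm{Fl}_\gamma^{0,s})\otimes\kappa)\big).\tag{4.1}$$

**Step 4.** The group $\Lambda$ permutes transitively the summands of $H_i(\mathrm{Fl}^s_\gamma)$ indexed by $\pi_0(\mathrm{Fl})$. So this module is induced from the $\Lambda^{\mathrm{sc}}$-module $H_i(\mathrm{Fl}_\gamma^{0,s})$, which is $u$-stable. Shapiro's lemma turns (4.1) into the required formula. ∎

### 4.2. Proof of Theorem 3.3.3

The subgroup $\Lambda^\sigma$ is central in every inner form, and compactness is preserved by conjugation in $G(K)$. So we may assume that $\gamma$ is compact.

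**Step 1.** For $G_\nu$ we may use the same Iwahori subgroup $I$ and the element $\nu w$. Then $\Phi_\nu=\nu(t)\circ\Phi$, so $u_\nu=\nu(t)_*\rho(\nu)u$. Hence
$$g_*^{-1}u_\nu g_*=b_*\rho(\nu)u\quad\text{on }H_*(\mathrm{Fl}_\gamma).$$
Put $N^s=H_*(\Lambda,H_*(\mathrm{Fl}^s_\gamma)\otimes\kappa)$. The operator $\rho(\nu)$ acts on it by $\kappa(\nu)^{-1}$. Theorem 3.3.1 for $G_\nu$ therefore gives
$$\kappa(\nu)\Theta_\nu^\kappa(g\gamma g^{-1})=\sum_s\theta(s)\operatorname{Tr}(b_*u,N^s).$$

**Step 2.** Decompose $N^s$ into generalized eigenspaces $N^s_\xi$ for $\pi_0(LT_\gamma)$. The operator $u$ permutes them as $\sigma$ permutes the characters $\xi$. So only the $\sigma$-invariant characters, that is, the $\xi\in\widehat T_\gamma^{\,\Gamma}$, contribute to the trace.

For such $\xi$, filter $N^s_\xi$ by the powers of the maximal ideal of $\xi$. This filtration is $u$-stable, and $b_*$ acts on its quotients by $\langle\xi,b\rangle$. We obtain
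$$\kappa(\nu)\Theta_\nu^\kappa(g\gamma g^{-1})=\sum_{\xi\in\widehat T_\gamma^{\,\Gamma}}c_\xi\langle\xi,b\rangle,\qquad c_\xi=\sum_s\theta(s)\operatorname{Tr}(u,N_\xi^s).$$

The operator $r(\lambda)$ acts on $N^s$ by $\kappa(\lambda)$. If $N^s_\xi\neq0$, Theorem 2.1.3 therefore gives
$$\sum_{\lambda\sim\mu}\xi(\lambda)=\sum_{\lambda\in W\mu}\kappa(\lambda)\quad\text{for all }\mu\in\Lambda.$$
These orbit sums separate the $W$-orbits in $\widehat T$. So the identification of $\Lambda_\gamma$ with $\Lambda$ can be chosen with $\xi=\kappa$. Both characters are Galois invariant, so each $w_\delta$ fixes $\kappa$.

**Step 3.** Suppose that the center of $G$ is a torus. Then the derived group of $\widehat G$ is simply connected, and by Steinberg's theorem the stabilizer of $\kappa$ in $W$ is $W_\kappa$. So every $\xi$ with $c_\xi\neq0$ lies in $\Xi(\gamma,\kappa)$. This proves (a) in this case.

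**Step 4.** In general, embed $G$ in $G_1=(G\times T)/Z(G)$, whose center is the torus $T$. Multiplication retracts $T_1=(T\times T)/Z(G)$ onto $T$. Let $\theta_1$ and $\kappa_1$ be the pullbacks of $\theta$ and $\kappa$.

The map between the neutral components of the two affine flag varieties is a universal homeomorphism. It respects Frobenius, the Springer actions of the simple reflections, and the maps to $\overline T\subseteq\overline T_1$. By (4.1), the function $\Theta^{\kappa_1}$ restricts to $\Theta^\kappa$ on compact elements, and the same holds on each inner form.

The roots are unchanged, so restriction maps $\Xi(\gamma,\kappa_1)$ into $\Xi(\gamma,\kappa)$. Thus (a) for $G_1$ implies (a) for $G$.

**Step 5.** In the situation of (b), we may arrange that the inner twisting is the identity on $T$. Its cocycle then takes values in $T^{\mathrm{ad}}(K)$. The map $X_*(T_1)\to X_*(T^{\mathrm{ad}})$ is surjective. By Lang's theorem, we may therefore assume that the Frobenius of $G'$ is $\operatorname{Ad}(\nu(t))\circ\sigma$ with $\nu\in X_*(T_1)$. Then $G'\subseteq(G_1)_\nu$.

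Stably conjugate elements of $G(F)$ and $G'(F)$ are related in $G_1$ as in (a). Since $\Xi(\gamma,1)=\{1\}$, part (a) for $G_1$ and the restriction property of Step 4 give (b). ∎

## Appendix A. Generalized trace

The result below combines [BV, Theorem A.2.5 and Proposition A.4.6]. We give a direct proof that avoids equivariant $K$-theory.

**A.1. Set up.** Let $L$ be a lattice and $\psi$ an automorphism of finite order $e$ with $L^\psi=0$. Let $\|\cdot\|$ be a $\psi$-invariant norm that is the maximum of finitely many integral linear forms. Form $A=A(L)$ as in 2.3, and put $\eta=(0,1)\in A$.

Let $R=\bigoplus R_n$ be a finitely generated graded $A$-module, with a degree-preserving bijection $u$ that is $\overline{\mathbb Q}_\ell$-linear and satisfies $ua=\psi(a)u$. Then $M=\varinjlim_\eta R_n$ is a finitely generated $\overline{\mathbb Q}_\ell[L]$-module. Define
$$\operatorname{Tr}_{\mathrm{gen}}(u,M)=\frac1{|L_\psi|}\sum_{\kappa:L_\psi\to\overline{\mathbb Q}_\ell^\times}\operatorname{Tr}\big(u,H_*(L,M\otimes\kappa)\big).\tag{A.1}$$

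**Proposition A.2.** *For large $n$ we have $\operatorname{Tr}(u,R_n)=\operatorname{Tr}_{\mathrm{gen}}(u,M)$.*

*Proof.* Let $\epsilon_n$ be the difference of the two sides. It is additive in exact sequences.

**Step 1.** Suppose that $R$ is finitely generated over $\overline{\mathbb Q}_\ell[\eta]$. Then $R_n\simeq M$ for large $n$. Decompose $M$ into generalized eigenspaces $M_\chi$ for $L$. Only $M_{\kappa^{-1}}$ contributes to $H_*(L,M\otimes\kappa)$.

Filter $M_{\kappa^{-1}}\otimes\kappa$ by the powers of the augmentation ideal, and use $H_i(L,\overline{\mathbb Q}_\ell)=\bigwedge^iL\otimes\overline{\mathbb Q}_\ell$. This shows that the $\kappa$-term in (A.1) is $\det(1-\psi)\operatorname{Tr}(u,M_{\kappa^{-1}})$. Now $\det(1-\psi)=|L_\psi|$, and $u$ moves every $M_\chi$ whose character $\chi$ is not $\psi$-invariant. So $\epsilon_n=0$ for large $n$.

**Step 2.** Suppose that the proposition fails. Choose a counterexample whose annihilator $\mathfrak a\subseteq A$ is maximal. This ideal is homogeneous and $\psi$-stable.

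Let $a\neq0$ in $(A/\mathfrak a)_d$ satisfy $\psi(a)=\zeta a$. Multiplication by $a$ is a morphism $(R,\zeta u)\to(R(d),u)$. Its kernel and cokernel have strictly larger annihilators, so they satisfy the proposition. Hence $\epsilon_{n+d}=\zeta\epsilon_n$ for large $n$.

Since $\epsilon_n$ is not eventually zero, $\zeta$ is determined by $d$. Thus $\psi$ acts by a scalar on each $(A/\mathfrak a)_d$. For a monomial $a=(\lambda,d)$, the power $a^e$ is then proportional modulo $\mathfrak a$ to
$$\prod_{i=0}^{e-1}\psi^i(a)=\eta^{ed}.$$
So $A/\mathfrak a$ is finite over $\overline{\mathbb Q}_\ell[\eta]$, and Step 1 gives a contradiction. ∎
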